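# Ultrarelativistic fluid dynamics without a floor: convergence and global solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spherically symmetric Einstein–Euler equations with $P=(\Gamma-1)\rho$ and give a class of explicit finite-volume schemes, of any formal order, that need no floor. For $1<\Gamma\le2$, with a time step independent of the solution, they keep the fluid state physical, keep $2m<r$, and satisfy discrete Hamiltonian and momentum constraints exactly. For $\Gamma<2$ we prove that, outside a reflecting sphere, they converge along subsequences to weak entropy solutions that exist for all time. The data may be large and discontinuous and may contain vacuum. Shrinking the sphere gives global weak solutions that include the centre; these may contain outgoing null dust.

## 1. Introduction

This paper gives a finite-volume method for a self-gravitating spherical fluid with $P=(\Gamma-1)\rho$, and proves that it converges. The starting point is the code of Neilsen and Choptuik [1], whose variables $\Pi$ and $\Phi$ made very large Lorentz factors accessible. That code resets $\Pi$ and $\Phi$ to a positive floor when they become too small, and its convergence was examined by numerical tests.

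Schemes that provably keep the fluid state physical have since been found in special relativity [2] and on prescribed spacetimes [3]. Xu and Wu [4] have added fully discrete entropy inequalities in flat space. For the coupled spherical system, Huang, Peng and Wu [5] prove admissibility of a high-order discontinuous Galerkin method for barotropic fluids with sound speed below that of light. They keep $2m<r$ by evolving a transformed mass function separately from the fluid, without imposing the Hamiltonian constraint. These are stability results rather than convergence theorems.

The closest convergence result is that of Groah and Temple [6]. Their Glimm scheme gives solutions locally in time, away from the centre, for data of bounded variation; see also [7]. For a Godunov scheme, Vogler and Temple [8] show that the limit is a solution if convergence and a total variation bound are assumed. Large-data results by compensated compactness are known for planar flow in flat space [9, 10] and for spacetimes with torus symmetry [11, 12], which have no centre.

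We prove three results.

* Theorem 1: for $1<\Gamma\le2$, on a mesh that may include the origin, the scheme runs for all time with $\Delta t=\Delta r/4$ and no floor.
* Theorem 2: for $1<\Gamma<2$, outside any reflecting sphere, it converges along subsequences to global bounded entropy solutions. Nothing is assumed about the numerical solution, and the data need not be small or of bounded variation.
* Theorem 3: if the sphere shrinks slowly enough as the mesh is refined, the limits are global weak solutions on $r\ge0$, possibly with outgoing null dust.

To our knowledge, the existence statements in Theorems 2 and 3 are themselves new. "Global" refers to polar time, whose slices do not enter a black hole. We do not prove uniqueness, a convergence rate, convergence for $\Gamma=2$, or convergence with the inner boundary held at $r=0$. No computations are reported.

## 2. Geometry and fluid model

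### 2.1. Fluid variables

In geometric units and polar-areal coordinates, the metric is $-\alpha^2dt^2+a^2dr^2$ plus $r^2$ times that of the unit sphere. Put
$$X=\alpha/a,\qquad y=r/a^2=r-2m .$$
Write the fluid velocity as $v=\tanh\theta$, and define
$$\varepsilon=\frac{2-\Gamma}{\Gamma},\qquad \gamma=\sqrt{1-\varepsilon^2},$$
$$G=2\pi r^2(\rho+P),\qquad A=Ge^{2\theta},\qquad B=Ge^{-2\theta},\qquad C=\varepsilon G .$$
We absorb a factor $4\pi r^2$ into the variables of [1]. They then split as
$$U=(\Pi,\Phi)=U^++U^-,\qquad U^+=(A,C),\qquad U^-=(C,B),$$
and their flux is $X(U^+-U^-)$. The quantities
$$E=\Pi+\Phi,\qquad S=\Pi-\Phi,\qquad f=A+B-2C$$
are $8\pi r^2$ times the energy density, momentum density and radial stress. They obey $Ef-S^2=4\gamma^2G^2$.

Solving $(\Pi-\varepsilon G)(\Phi-\varepsilon G)=G^2$ gives
$$G=\frac{2\Pi\Phi}{\varepsilon E+\sqrt{\varepsilon^2E^2+4\gamma^2\Pi\Phi}},\qquad \varepsilon G<\min(\Pi,\Phi).$$
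Thus each $U$ in the open quadrant is a state with $\rho>0$ and $|v|<1$. The splitting extends continuously to the boundary of the quadrant, where $G=0$. There $U=0$ is vacuum and the other points are null dust. We call $U$ *regular* if it is zero or lies in the open quadrant. Inequalities between vectors are componentwise.

### 2.2. Equations of motion

Since $4\pi r^2P=(1-\varepsilon)G$ and $4\pi r^2\rho=(1+\varepsilon)G$, the fluid equations of [1] become
$$\partial_tU+\partial_r\big[X(U^+-U^-)\big]=\sigma\,(1,-1),\qquad
\sigma=XG\Big[\frac{2-\varepsilon}{r}-\frac{\varepsilon+2\gamma^2G}{y}\Big].\tag{1}$$
We work on $r>b\ge0$. If $b>0$, the sphere $r=b$ is a reflecting wall enclosing no mass. The Hamiltonian constraint and the slicing condition, normalized at infinity, give
$$y=r-\int_b^rE\,dr',\qquad \ln X=-\int_r^\infty\Big(\frac{1-2C}{y}-\frac1{r'}\Big)dr'.\tag{2}$$
For bounded $U$ the second formula is equivalent to $X=(y/r)\exp[-\int_r^\infty(A+B)y^{-1}dr']$. The momentum constraint is $\partial_ty=XS$.

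### 2.3. Initial data and weak solutions

Fix bounded measurable data $\rho\ge0$ and $\theta$ on $r>0$. We assume only that $\rho$ vanishes for large $r$ and that $2m<r$ for all $r>0$. Let $M$ be the total mass. When $b>0$ we discard the matter in $r<b$, which can only increase $y$.

A *weak solution* is a function $U\ge0$ of bounded total mass with the following properties.

1. The functions $y$ and $X$ defined by (2) have positive lower bounds on compact subsets of $\{t\ge0,\ r>b\}$.
2. For every $\varphi\in C^1_c([0,\infty)\times[b,\infty);\mathbb R^2)$ with $\varphi_1=\varphi_2$ at $r=b$,
$$\iint\big[U\cdot\partial_t\varphi+X(U^+-U^-)\cdot\partial_r\varphi+\sigma(\varphi_1-\varphi_2)\big]\,dr\,dt+\int U\cdot\varphi\big|_{t=0}\,dr=0.\tag{3}$$
3. In the sense of distributions on $\{t>0,\ r>b\}$,
$$\partial_t\big(ar^2\rho^{1/\Gamma}\cosh\theta\big)+\partial_r\big(\alpha r^2\rho^{1/\Gamma}\sinh\theta\big)\ge0.\tag{4}$$

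Inequality (4) is the second law of thermodynamics. Taking $\varphi_1=\varphi_2$ in (3) gives the momentum constraint and conservation of the total mass.

## 3. Numerical method

### 3.1. The scheme

Let $r_j=b+jh$, $\Delta t=h/4$ and $t_n=n\Delta t$. Cell $i\ge1$ is $(r_{i-1},r_i)$, and $U_i^0$ is the average of the data over it. Quantities without a time index are at level $n$. A ghost cell carries $U_0=(\Phi_1,\Pi_1)$. The metric is computed from the fluid by
$$y_j=r_j-h\sum_{i=1}^jE_i,\qquad X_j=\frac{y_j}{r_j}\exp\Big(-h\sum_{i>j}\frac{A_i+B_i}{y_i}\Big),\tag{5}$$
with $y_0/r_0=1$. One step is
$$F_j=X_j(U_j^+-U_{j+1}^-)+\delta F_j,\qquad U_i^*=U_i-\tfrac14(F_i-F_{i-1}),\qquad U_i^{n+1}=U_i^*+\Sigma_i(1,-1).\tag{6}$$
Here $\Sigma_i$ is the point of $[-\Pi_i^*/2,\ \Phi_i^*/2]$ nearest to $\Delta t\,(\sigma_i+\delta\sigma_i)$, and $\sigma_i$ is the source in (1) evaluated from $G_i,r_i,y_i,X_i$. Unlike a floor, this limiting adds no energy and introduces no density scale.

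The corrections $\delta F_j$ and $\delta\sigma_i$ may be chosen in any way such that the two components of $\delta F_0$ sum to zero and
$$|\delta F_j|\le\beta_jX_j(U_j^++U_{j+1}^-),\qquad|\delta\sigma_i|\le\beta_iG_i/r_i,\qquad\beta_j=\min(1,Lh/r_j).\tag{7}$$
The constant $L>0$ is fixed and arbitrary.

Zero corrections give a first-order Lax–Friedrichs method. For higher order, take the time-averaged fluxes and sources of any conservative method, for example one built from the Riemann solver and reconstruction of [1], and clip them to (7). On a compact part of $r>b$ where the exact solution is smooth and $\rho>0$, these differ from the first-order values by $O(h)$. For large $L$ the clipping therefore leaves the truncation error there unchanged. This is flux correction in the sense of [13]; bounds on the correction were used to prove convergence for scalar laws in [14].

### 3.2. Positivity without a floor

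**Theorem 1.** *Let $1<\Gamma\le2$, $b\ge0$ and $h>0$. The scheme is defined for all $n$ and conserves the total mass. For all $i,j\ge1$,*
$$U_i^{n+1}\ge\tfrac14U_i^n\ge0,\qquad y_j^n\ge e^{-4t_n/r_j}\min_{l\ge j}y_l^0>0.\tag{8}$$
*Besides the Hamiltonian constraint in (5), it satisfies the momentum constraint*
$$y_j^{n+1}=y_j^n+\Delta t\,(1,1)\cdot F_j.\tag{9}$$

*Proof.* Suppose $U_i\ge0$ and $y_j>0$ for $i,j\ge1$. Then $0<X_j\le y_j/r_j\le1$, and (7) gives
$$-2X_jU^-_{j+1}\le F_j\le2X_jU_j^+ .$$
Hence $U_i^*\ge U_i-\frac12(U_i^++U_i^-)=\frac12U_i$, and so $U_i^{n+1}\ge\frac14U_i$. Summing (6) over cells and components, with $(1,1)\cdot F_0=0$, gives (9). Only finitely many cells are occupied, so the total mass is conserved.

By (5), $h\Phi_{j+1}\le h+y_j-y_{j+1}$. Using also $X_j\le y_j/r_j$, we find
$$y_j^{n+1}\ge y_j-\tfrac12X_j\,h\Phi_{j+1}\ge\Big(1-\frac{X_j}2-\frac h{2r_j}\Big)y_j+\frac{X_j}2\,y_{j+1}.$$
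Both coefficients are non-negative because $r_j\ge h$. So one step multiplies $\min_{l\ge j}y_l$ by at least $1-h/(2r_j)\ge e^{-4\Delta t/r_j}$. ∎

The last estimate is a discrete form of the familiar monotonicity of $m$ along ingoing light rays.

## 4. Convergence for the Einstein/fluid system

From now on $1<\Gamma<2$, so that $0<\varepsilon,\gamma<1$. We use the Riemann invariants
$$\Omega_\pm=Ge^{\pm2\theta/\gamma},$$
set to zero in vacuum. Regular states satisfy $E\le4\max(\Omega_+,\Omega_-)$. Discrete solutions are regarded as piecewise constant functions.

**Theorem 2.** *Let $b>0$. Every sequence of discrete solutions with $h\to0$ has a subsequence that converges almost everywhere, and boundedly on finite time intervals, to a weak solution on $[0,\infty)\times(b,\infty)$. The limit takes regular values. On finite time intervals $\Omega_\pm$ are bounded and $y$ is Lipschitz.*

Fix $T>0$ and a positive radius $r_*\ge b$. We write $K$ and $\kappa$ for positive constants that depend only on $\Gamma,L,T,r_*$ and the data. In particular, they are independent of $h$ and, for fixed $r_*$, of $b$. By (5) and (8),
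$$y_j\ge\kappa,\qquad \kappa\le X_j\le1\qquad(r_j\ge r_*,\ t_n\le T).\tag{10}$$

### 4.1. A single time step

In Lemmas 1 and 2, assume that at a time $t_n\le T$ all states are regular with $E\le\Lambda$, and that cell $i$ lies in $r\ge r_*$. The symbol $O(\cdot)$ and the meaning of "small $h$" may depend on $\Lambda$. The constants $K$ and $\kappa$ do not. Put
$$\lambda=X_i/4,\qquad\hat U=(1-\lambda)U_i+\lambda U_{i-1}^++\lambda U_{i+1}^- .$$

**Lemma 1.** *For small $h$ the source is not limited, $U_i^{n+1}$ is regular, and*
$$|U_i^{n+1}-\hat U|\le Kh(1+G_i)\,\hat U.\tag{11}$$

*Proof.* Expanding (5), the terms in $A+B$ cancel:
$$\ln\frac{X_i}{X_{i-1}}=h\Big(\frac{1-2C_i}{y_i}-\frac1{r_i}\Big)+O(h^2).\tag{12}$$
Thus $|X_i-X_{i-1}|\le Kh(1+G_i)$. Next,
$$|\sigma_i+\delta\sigma_i|\le K(1+G_i)G_i\le K(1+G_i)\min(\Pi_i,\Phi_i).$$
As $U_i^*\ge U_i/2$, the source is not limited for small $h$. Therefore
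$$U_i^{n+1}-\hat U=-\tfrac14(X_i-X_{i-1})(U_{i-1}^+-U_i^-)-\tfrac14(\delta F_i-\delta F_{i-1})+\Delta t(\sigma_i+\delta\sigma_i)(1,-1).\tag{13}$$
By (10), each of $U_i$, $U_{i-1}^+$ and $U^-_{i+1}$ is at most $K\hat U$. This gives (11). Since $\hat U$ is regular, so is $U_i^{n+1}$. ∎

### 4.2. A maximum principle

The factor $G_i$ in (11) comes from self-gravity, and taken alone it would allow blow-up in finite time. However, the enclosed mass changes along each sound ray at a rate comparable to $G$ and with a fixed sign. We therefore weight $\Omega_\pm$ by an exponential of the mass. Position-dependent invariant regions were used for Newtonian spherical flow by Tsuge [15].

Let $m_j=(r_j-y_j)/2$, $\mu_i=m_{i-1}+m_i$ and $\mu_0=-\mu_1$. Then $|\mu_i|\le2M$. By (5), (9) and (12),
$$\mu_{l+1}-\mu_l=\tfrac h2(E_l+E_{l+1}),\qquad
\mu_i^{n+1}-\mu_i=-\tfrac{\lambda h}2(\Pi_{i-1}+\Pi_i-\Phi_i-\Phi_{i+1})+O(h^2).\tag{14}$$

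**Lemma 2.** *There are positive constants $k,\kappa_1,K_1$, with the same dependence as $K$, such that the following holds for either sign. Let $H\ge1$ be a $C^2$ function on $[r_{i-1},r_{i+1}]$ with $0\le\pm H'\le\kappa_1H^2$ and $|H'|+|H''|\le\Lambda H$. If*
$$\Omega_\pm(U_l)\le H(r_l)e^{\pm k\mu_l}\qquad(l=i-1,i,i+1),$$
*then, for small $h$,*
$$\Omega_\pm(U_i^{n+1})\le(1+K_1h)\,H(r_i)\,e^{\pm k\mu_i^{n+1}}.$$

*Proof.* Reflection about cell $i$, with $\Pi\leftrightarrow\Phi$ and $\mu\to-\mu$, preserves the form of $\hat U$, (11) and (14). So it suffices to treat $\Omega_+$. By (11) and (A.1),
$$\Omega_+(U_i^{n+1})\le\big[1+K_0h(1+G_i)\big]\,\Omega_+(\hat U),\tag{15}$$
where $K_0$ is a constant of the same kind as $K$. Take $d_0$ and $\kappa_0$ from Lemma A. By (10) we can choose $k$ so that $k\lambda\kappa_0\ge K_0+1$. Set
$$K_1=K_0+1,\qquad\kappa_1=\tfrac12e^{-d_0/\gamma-2kM}.$$

We may assume $\hat U\ne0$. Let $\hat\theta$ be its rapidity. If $e^{2\hat\theta}\le h^{1/2}$, then $\Omega_+(\hat U)=O(h^{1/2})$ and the claim follows.

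Otherwise apply Lemma A at $\hat U$, with its weights $c_\pm$ and linear forms $\ell$ and $N$. Now $c_+\ge h^{1/2}c_-$. Put
$$(\omega_{i-1},\omega_i,\omega_{i+1})=(\lambda c_+,\ 1-\lambda,\ \lambda c_-),\qquad N_l=N(U_l)=c_-\Pi_l-c_+\Phi_l .$$
The $\omega_l$ sum to one, and (14) gives
$$\sum_l\omega_l(\mu_l-\mu_i^{n+1})=\tfrac{\lambda h}2\,(N_{i-1}+2N_i+N_{i+1})+O(h^2).$$
Call cell $l$ *slack* if $U_l$ is fast in the sense of Lemma A, or if $\Omega_+(U_l)$ is at most half its assumed bound. Expand $\Omega_+(\hat U)=\ell(\hat U)$ by linearity. Cell $l$ contributes at most $\omega_lH(r_l)e^{k\mu_l}$, with a further factor $1-\kappa_0$ if it is slack. Hence
$$\frac{\Omega_+(\hat U)}{H(r_i)e^{k\mu_i^{n+1}}}\le1+\lambda h(c_--c_+)\frac{H'}H(r_i)+\frac{k\lambda h}2(N_{i-1}+2N_i+N_{i+1})-\frac{\kappa_0}2\sum_{l\ \rm slack}\omega_l+O(h^2).\tag{16}$$

Consider $l=i\pm1$. If $N_l>0$, the cell is fast. We have $N_l\le c_-\Lambda$ and $\omega_l\ge\lambda h^{1/2}c_-$, so for small $h$ its slack term outweighs its $N_l$ term. Both neighbours may therefore be dropped from (16).

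If cell $i$ is slack, the right side of (16) is at most $1-\kappa_0/4$ for small $h$, and (15) gives the claim.

If cell $i$ is not slack, then $N_i\le-\kappa_0G_i$. Moreover the term in $H'$ is at most $hG_i$. Indeed, for $\hat\theta\ge0$ it is non-positive, since $c_+\ge c_-$. For $\hat\theta<0$ we have $2\theta_i\le d_0$, so
$$G_i\ge e^{-d_0/\gamma}\Omega_+(U_i)\ge\kappa_1H\ge H'/H .$$
The right side of (16) is thus at most $1-K_0hG_i+O(h^2)$. This cancels the term in $G_i$ in (15). ∎

We apply the lemma twice. The initial averages are regular with $\Omega_\pm\le K$, because $\Pi/\Phi$ increases with $\theta$ and bounds on this ratio survive averaging.

First take $r_*=b$ and, at step $n$, the constant function $H=H_0(1+K_1h)^n$ with $H_0$ large. The ghost cell satisfies the hypothesis, since $\Omega_\pm(U_0)=\Omega_\mp(U_1)$ and $\mu_0=-\mu_1$. The induction closes with $\Lambda=4H_0e^{4K_1T+2kM}$, which is independent of $h$. So, for small $h$,
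$$\Omega_\pm(U_i^n)\le K_b\qquad(t_n\le T),\tag{17}$$
where $K_b$ may depend on $b$.

Next take $r_*>b$, with its own constants $k,\kappa_1,K_1,H_0$, and use the lower sign with
$$H(r)=(1+K_1h)^n\Big[H_0+\frac1{\kappa_1(r-r_*)}\Big],\qquad r>r_*.$$
This satisfies $0\le-H'\le\kappa_1H^2$. By (17), the bound $\Omega_-\le He^{-k\mu}$ holds automatically within some distance of $r_*$ that is independent of $h$. Beyond that distance Lemma 2 propagates it. So, for $h$ small depending on $b$,
$$\Omega_-(U_i^n)\le K\qquad(r_i\ge2r_*,\ t_n\le T),\tag{18}$$
with $K$ independent of $b$.

### 4.3. Entropy production and proof of Theorem 2

Bounds in this subsection may depend on $b$. Let $\eta=J^++J^-$ and $q=J^+-J^-$ be any entropy pair from Appendix A. By (A.3) and the concavity of $J^\pm$,
$$\eta(\hat U)\ge(1-\lambda)\eta_i+\lambda J_{i-1}^++\lambda J^-_{i+1}+\Delta_i,$$
where
$$\Delta_i=J^+\big((1-\lambda)U_i^++\lambda U_{i-1}^+\big)-(1-\lambda)J_i^+-\lambda J_{i-1}^+\ge0 .$$
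Put $Q_j=X_j(J_j^+-J_{j+1}^-)$. Since $\eta$ is concave,
$$\begin{aligned}D_i^n&:=\frac{\eta_i^{n+1}-\eta_i}{\Delta t}+\frac{Q_i-Q_{i-1}}h\\
&\ge\frac{\Delta_i}{\Delta t}+\frac{X_i-X_{i-1}}h(J_{i-1}^+-J_i^-)+\nabla\eta(U_i^{n+1})\cdot\frac{U_i^{n+1}-\hat U}{\Delta t}.\end{aligned}\tag{19}$$
The last term is read as zero if $\hat U=0$.

*Compactness.* The last two terms of (19) are bounded, by (11), (12), (17) and (A.2). Up to time $T$ the support stays in a fixed interval, and $\sum h\Delta t\,D_i^n$ telescopes to a bounded quantity. Consequently
$$\sum h\Delta t\,|D_i^n|=O(1),\qquad\sum h\Delta t\,\Delta_i=O(h).\tag{20}$$

The regular states obeying (17) form a compact set. Indeed $\Omega_+=A^{1/\gamma}G^{1-1/\gamma}$ and $\Omega_-=B^{1/\gamma}G^{1-1/\gamma}$, so one of them diverges near any non-zero boundary point. On this set, and for $\kappa\le\lambda\le1/4$, the gap $\Delta_i$ is continuous. By strict concavity it vanishes only when $U_{i-1}=U_i$. Hence (20) gives $U_i-U_{i-1}\to0$ in measure, and then (11) gives $U_i^{n+1}-U_i\to0$ in measure.

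Interpolate $\eta_i^n$ linearly in $t$, and $Q_j$ and $X_j$ linearly in $r$. The resulting field $(\eta,Q)$ has divergence $D_i^n$, which is bounded in $L^1$. It differs from $(\eta(U),Xq(U))$ by a bounded field that tends to zero in measure. Proposition B therefore applies. The only boundary state available is $0$, so the Young measure is a Dirac mass almost everywhere. A diagonal subsequence then converges almost everywhere for all $T$.

*The equations.* By (5) and (12), the quantities $y_j$, $X_j$ and $(X_j-X_{j-1})/h$ converge boundedly in measure to $y$, $X$ and $\partial_rX$, and (2) holds. Multiply (6) by $\varphi$ and sum by parts. The corrections are $O(h)$, and the wall term vanishes in the limit because $(1,1)\cdot F_0=0$. This gives (3). The function $y$ is Lipschitz because $\partial_ry=1-E$ and $\partial_ty=XS$.

*The entropy inequality.* Drop $\Delta_i$ from (19), insert (13), and test with $\chi\ge0$ supported in $\{t>0,\ r>b\}$. After summation by parts, the flux corrections contribute
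$$\sum h\Delta t\,\big[\chi_{i+1}\nabla\eta(U_{i+1}^{n+1})-\chi_i\nabla\eta(U_i^{n+1})\big]\cdot\delta F_i/h .$$
By (7) and (11), $|\delta F_i|/h$ is bounded by a multiple of each of $U_i^{n+1}$ and $U_{i+1}^{n+1}$. By (A.2), the integrand is then bounded by a multiple of $\eta_i^{n+1}+\eta_{i+1}^{n+1}$. So it tends to zero in measure where the limit is vacuum. Elsewhere it does so by continuity of $\nabla\eta$. The other terms pass to the limit by the same two cases, and we obtain
$$\partial_t\eta+\partial_r(Xq)\ge(1-p)\,q\,\partial_rX+\sigma(\partial_\Pi-\partial_\Phi)\eta .\tag{21}$$
Here $p$ is the degree of homogeneity of $\eta$, and the right side is zero in vacuum.

For the pair with parameter $z=1$ we have $p=(1+\varepsilon)/2=1/\Gamma$ and
$$(\eta,q)=2G^p(\cosh\theta,\sinh\theta),\qquad(\partial_\Pi-\partial_\Phi)\eta=-\frac q{2G},\qquad\eta S-qE=2(1-\varepsilon)Gq .$$
Let $Z=ar^{1-\varepsilon}=r^{3/2-\varepsilon}y^{-1/2}$. The right side of (21) and $-(\eta\,\partial_t+Xq\,\partial_r)\ln Z$ both equal
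$$Xq\Big[\frac1{2y}-\frac{3-2\varepsilon}{2r}+\frac{(1-\varepsilon)G}y\Big].$$
Multiplying (21) by the locally Lipschitz function $Z$ therefore gives (4). ∎

## 5. The origin

Bounds such as (17) cannot be expected at $r=0$, where this fluid can form naked singularities [16]. We shrink the wall instead, as Chen and Perepelitsa [17] did for Newtonian gas dynamics. The outcome is a fluid counterpart of Christodoulou's generalized scalar field solutions [18].

We must allow for energy leaving the centre at the speed of light. A *weak solution with null dust* has the form $U=U_f+(\mathcal N,0)$. Here $U_f$ is a function with regular values, and $\mathcal N=\mathcal N_t(dr)\,dt$ is a non-negative measure singular with respect to $\rho\,dr\,dt$. The conditions of section 2.3 are imposed with $A$ replaced by $A(U_f)+\mathcal N$. The quantities $B,C,G,\rho,\theta$ are those of $U_f$. The product $X\mathcal N$ is defined because (2) makes $X$ continuous in $r$.

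**Theorem 3.** *There is a function $h_0(b)>0$ with the following property. Every sequence of discrete solutions with $b\to0$ and $h\le h_0(b)$ has a subsequence that converges weakly, as measures, to a weak solution with null dust on $[0,\infty)\times(0,\infty)$. The density $\rho$ converges in $L^1_{\rm loc}$ on $r>0$. The limit satisfies (3) with $b=0$, has total mass $M$, and has no point mass at the centre.*

We do not know whether $\mathcal N$ can be non-zero, and $h_0$ is not explicit.

*Proof.* By Theorem 2 we can choose $h_0(b)$ so that every discrete solution with $h\le h_0(b)$ is within distance $b$, in $L^1(\{t\le1/b\})$, of some limit $U^b$ from that theorem. Otherwise some sequence with $h\to0$ would have no convergent subsequence. Since $G$ is a Lipschitz function of $U$ (Appendix A), it suffices to treat a sequence $U^b$, extended by zero to $r<b$.

These solutions have mass at most $M$ and, for $t\le T$, a common bounded support. They inherit (10), (18) and $X\le y/r\le1$. By (21) and (A.2), on $r>r_*$,
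$$\partial_t\eta+\partial_r(Xq)\ge-K(1+G)\eta .\tag{22}$$
Constants may now depend on the entropy pair, but not on $b$.

*Step 1: a bound on $G\eta$.* From (1), the two constraints and $Ef-S^2=4\gamma^2G^2$,
$$\partial_t\frac Sy+\partial_r\frac{Xf}y=\frac{2(2-\varepsilon)XG}{ry}-\frac{X(A+B)}{y^2}.$$
The quadratic terms have cancelled, so the right side is bounded by $KE$ in modulus. Put $\psi=\int_r^\infty(S/y)\,dr'$. On $r\ge r_*$ it follows that $|\psi|\le K$ and $|\partial_t\psi-Xf/y|\le K$. By (A.4),
$$\eta\,\partial_t\psi+Xq\,\partial_r\psi\ge\frac Xy(\eta f-qS)-K\eta\ge\kappa G\eta-K\eta .$$

Test (22) with $\chi e^{k\psi}$, where $k$ is a constant and $\chi=\chi_1(t)\chi_2(r)$ is a cutoff with $\int|\chi_1'|\,dt\le2$. Since $\eta\le KE^p$ with $p<1$, the integral $\int\eta\,dr$ is bounded at each time. We obtain
$$(k\kappa-K)\iint\chi e^{k\psi}G\eta\le K(k,\chi_2).$$
Choose $k>K/\kappa$. As $r_*$ and $T$ are arbitrary, $G\eta$ is bounded in $L^1([0,T]\times[r_*,\infty))$ for all $r_*$ and $T$. A non-negative distribution is a measure, so (22) now shows that $\partial_t\eta+\partial_r(Xq)$ is locally bounded as a measure.

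*Step 2: higher integrability.* By (18), away from the centre,
$$e^\theta\ge\kappa G^{\gamma/2},\qquad B\le KG^{1-\gamma}.\tag{23}$$
For $z=1$ this gives $G\eta\ge\kappa G^{(3+\varepsilon+\gamma)/2}$. Since $\varepsilon+\gamma>1$, the exponent exceeds $2$. Hence $G^2$ is equi-integrable on $[0,T]\times[r_*,\infty)$. By (2), $\partial_rX$ is locally bounded in $L^2$.

*Step 3: the limit in $r>0$.* Proposition B now applies. Along a subsequence, $U^b$ converges in measure to a state $U_f$ in the open quadrant on some set. Off that set the Young measure is carried by the boundary, and there we put $U_f=0$. By Step 2 and (23), $G^b$ and $B^b$ converge to $G(U_f)$ and $B(U_f)$ in $L^2([0,T]\times[r_*,\infty))$. The functions $\eta$ and $q$ are sublinear and vanish on the boundary, so they converge in $L^1_{\rm loc}$.

Both derivatives of $y^b$ are bounded by $1+E^b$, so a further subsequence converges almost everywhere. For almost every $t$, the measures $E^b(t,\cdot)$, and hence $A^b(t,\cdot)$, then converge weakly. Call the latter limit $\bar A$. Since
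$$\int_0^\delta E^b\,dr\le\delta,\tag{24}$$
no mass collects at the centre. Passing to a subsequence again, (2) shows that $X^b(t,\cdot)$ converges locally uniformly in $r>0$ for almost every $t$. We can therefore pass to the limit in (2) and (4), and in (3) for test functions vanishing near $r=0$.

*Step 4: the equation of state.* Apply Lemma B1 to the fields $(\Pi,X(A-C))$ and $(\Phi,X(C-B))$. Their divergences are $\pm\sigma$. Their determinant is $-2X(AB-C^2)=-2\gamma^2XG^2$, which converges in $L^1_{\rm loc}$. So the absolutely continuous part of $\bar A$ has a density satisfying $\bar A_{\rm ac}B=G^2$. It equals $A(U_f)$ wherever $G>0$. Thus $\mathcal N=\bar A-A(U_f)$ is non-negative and singular with respect to $\rho\,dr\,dt$.

*Step 5: the centre.* A test function in (3) is a sum $(\chi_1,\chi_1)+(\chi_2,-\chi_2)$, where $\chi_1$ and $\chi_2$ are functions of $(t,r)$ and $\chi_2(t,0)=0$. For the first part, (3) holds for each $U^b$ and contains no source. It passes to the limit because, by (24), the region $r<\delta$ contributes $O(\delta)$ uniformly in $b$.

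For the second part we work with the limit. Multiply $\chi_2$ by $\zeta(r/\delta)$, where $\zeta$ increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. As $|\chi_2|\le Kr$, the term containing $\zeta'$ is $O(\delta)$ by (24). Since $X\le rX/y\le1$,
$$r\sigma=O(G)-2\gamma^2(rX/y)G^2 .$$
The first term is integrable up to $r=0$, and the second has one sign. Choosing $\chi_2\ge0$ equal to $r$ near the centre for $t\le T$, monotone convergence shows that the second is integrable too. Dominated convergence now removes the cutoff for every $\chi_2$. ∎

## Appendix A. Characteristic structure and entropies

**Relative perturbations.** We have
$$d\ln\Pi=d\ln G+2(A/\Pi)\,d\theta,\qquad d\ln\Phi=d\ln G-2(B/\Phi)\,d\theta ,$$
and $A/\Pi+B/\Phi\ge1$. So $d\ln G$ is a convex combination of $d\ln\Pi$ and $d\ln\Phi$, and $2|d\theta|\le|d\ln\Pi-d\ln\Phi|$. It follows that $G$ is Lipschitz, with partial derivatives at most $1/\varepsilon$. It also follows that, for regular $U$ and $\delta\le\frac12$,
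$$|U'-U|\le\delta U\quad\Longrightarrow\quad\Omega_\pm(U')\le(1+K\delta)\,\Omega_\pm(U).\tag{A.1}$$

**Supporting lines.** Given a state $\hat U$ in the open quadrant with rapidity $\hat\theta$, define $c_\pm>0$ by
$$c_++c_-=1,\qquad c_+/c_-=(1+\gamma)e^{2\hat\theta}/\varepsilon .$$
Define two linear forms,
$$\ell(\Pi,\Phi)=\gamma^{-1}e^{2\hat\theta/\gamma}\big(c_+e^{-2\hat\theta}\Pi-c_-e^{2\hat\theta}\Phi\big),\qquad N(\Pi,\Phi)=c_-\Pi-c_+\Phi .$$

**Lemma A.** *We have $\ell(\hat U)=\Omega_+(\hat U)$. There are $d_0>0$ and $0<\kappa_0\le\frac12$, depending only on $\Gamma$, with the following property. Call a regular state $V\neq0$ fast if $2(\theta-\hat\theta)>d_0$. Then:*

* *if $V$ is fast, $\ell(V^\pm)\le(1-\kappa_0)\,c_\pm\Omega_+(V)$;*
* *if $V$ is regular and not fast, $\ell(V^\pm)\le c_\pm\Omega_+(V)$ and $N(V)\le-\kappa_0G(V)$.*

*Proof.* Let $d=2(\theta-\hat\theta)$. Using $\varepsilon^2=(1-\gamma)(1+\gamma)$, substitution gives $\ell(V^\pm)=c_\pm\Omega_+(V)\,g_\pm(d)$, where
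$$g_+=\gamma^{-1}e^{-d/\gamma}(e^d-1+\gamma),\qquad g_-=\gamma^{-1}e^{-d/\gamma}(1+\gamma-e^{-d}).$$
Here $g_\pm(0)=1$, and $g_\pm'$ has the sign of $-d$. Similarly,
$$N(V)=\varepsilon G\Big[c_+\Big(\frac{e^d}{1+\gamma}-1\Big)+c_-\Big(1-\frac{e^{-d}}{1-\gamma}\Big)\Big].$$
Both inner brackets increase with $d$ and are negative at $d=0$. Choose $d_0>0$ at which both are still negative, and then choose $\kappa_0$ small. ∎

**Entropies.** For $z\ne0$ put
$$R=\frac\varepsilon2\Big(z+\frac1z\Big),\qquad s=\frac\varepsilon{2\gamma}\Big(z-\frac1z\Big),\qquad p=\frac{1+R}2 .$$
Then $R^2-s^2=\varepsilon^2(1-s^2)$. Let $I$ be the interval of $z>0$ on which $R+|s|<1$; it contains $z=1$. For $z\in I$ we have $|s|<R<1$, and
$$\xi:=\frac{\varepsilon(1+s)}{R+s}=\frac{R-s}{\varepsilon(1-s)}=\frac{1+\gamma+\varepsilon z}{\varepsilon+(1+\gamma)z}\in(\varepsilon,1/\varepsilon).$$
Define two functions on the closed quadrant,
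$$J^+(A,C)=A^{\frac{1+s}2}(C/\varepsilon)^{\frac{R-s}2},\qquad J^-(C,B)=\xi\,B^{\frac{1-s}2}(C/\varepsilon)^{\frac{R+s}2}.$$
In each, the exponents are positive with sum $p<1$. So $J^\pm$ are concave, and strictly so on segments joining regular points.

For a state $U$ write $J^\pm=J^\pm(U^\pm)$, $\eta=J^++J^-$ and $q=J^+-J^-$. Explicitly,
$$J^+=G^pe^{(s+1)\theta},\qquad J^-=\xi G^pe^{(s-1)\theta}.$$
Thus $|q|\le\eta\le KE^p$, and $\eta$ vanishes on the boundary of the quadrant.

The first two expressions for $\xi$ say exactly that $\nabla J^+(U^+)=\nabla J^-(U^-)$. By the chain rule this common gradient is $\nabla\eta(U)$. Hence
$$\nabla\eta>0,\qquad\nabla\eta\cdot U^\pm=pJ^\pm,\qquad G|\nabla\eta|\le\eta/\varepsilon .\tag{A.2}$$
Equality of the gradients and concavity also give
$$\eta(U)=\max\{J^+(V)+J^-(V'):\ V+V'=U,\ \ V,V'\ge0\}.\tag{A.3}$$
In particular $\eta$ is concave. This is the kinetic structure of entropy-satisfying flux splittings described by Bouchut [19]. Finally, $AJ^-=\xi GJ^+$ and $BJ^+=GJ^-/\xi$, so
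$$\eta f-qS=2G\big[(\xi-\varepsilon)J^++(\xi^{-1}-\varepsilon)J^-\big]\ge\kappa G\eta .\tag{A.4}$$

## Appendix B. Compactness

We follow the strategy of Tartar and DiPerna [20, 21]. For bounded sequences, the Young measure reduction for this fluid is due to LeFloch and Yamazaki [9]. Section 5 needs a version for unbounded sequences that uses only the entropies above, so we give a complete proof. Lemma B1 rests on an interaction identity of the kind used in [22]. Analytic continuation in the parameter of exponential entropies was used by Huang and Wang [23] for the Newtonian isothermal gas.

**Lemma B1.** *Let $V_k=(u_k,f_k)$ and $V_k'=(u_k',f_k')$ be fields on an open set of the $(t,r)$ plane, each individually bounded. Assume $u_k\ge0$ and $|f_k|\le K(1+u_k)$, and likewise for $V_k'$. Suppose their divergences are locally bounded as measures, uniformly in $k$. Suppose also that $V_k$, $V_k'$ and $\det(V_k,V_k')$ converge weakly as measures. Let $\bar V,\bar V',\bar D$ be the densities of the absolutely continuous parts of the limits. Then $\bar D=\det(\bar V,\bar V')$ almost everywhere.*

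*Proof.* We may assume that $|{\rm div}\,V_k|+|{\rm div}\,V_k'|$ converges weakly to a measure. At almost every point, this measure gives mass $O(\delta^2)$ to the square of side $\delta$, and the three limits, magnified by $1/\delta$, tend to their constant densities. Magnification divides the total variation of a divergence by $\delta$. A diagonal sequence therefore reduces the claim to the following case: the domain is a square, the limits are constants, and the divergences tend to zero in total variation.

For a cutoff $\chi(r)$, the derivative of $g_k(t)=\int\chi u_k\,dr$ is $\int\chi'f_k\,dr$ plus a measure whose mass tends to zero. So $g_k$ is locally bounded in $BV$, and hence locally bounded. Applying this to a wider cutoff bounds $\int|\chi'f_k|\,dr$ locally uniformly in $t$. Thus $g_k$ is equi-Lipschitz up to a uniformly small error, and it converges locally uniformly.

Now take a product cutoff $\chi(t,r)$ and put $W=\chi(V_k-\bar V)$ and $W'=\chi(V_k'-\bar V')$. Let
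$$\psi=\int_{-\infty}^rW_1\,dr',\qquad\psi'=\int_r^\infty W_1'\,dr'.$$
Since $u_k,u_k'\ge0$, sharp cutoffs in $r$ can be bracketed by smooth ones. The previous paragraph then shows that $\psi,\psi'\to0$ uniformly.

For smooth compactly supported fields, integration by parts gives
$$\iint\det(W,W')=-\iint\big(\psi\,{\rm div}\,W'+\psi'\,{\rm div}\,W\big).$$
By mollification, our fields satisfy
$$\Big|\iint\det(W,W')\Big|\le\|\psi\|_\infty\|{\rm div}\,W'\|+\|\psi'\|_\infty\|{\rm div}\,W\|,$$
where the divergences are measured in total variation. The right side tends to zero. The integral on the left tends to $[\bar D-\det(\bar V,\bar V')]\iint\chi^2$. ∎

**Lemma B2.** *Let $\nu$ be a probability measure on the closed quadrant with $\nu(E+G^2)<\infty$. Suppose that the entropy pairs with any parameters $z,z'\in I$ satisfy*
$$\nu(\eta q'-\eta'q)=\nu(\eta)\nu(q')-\nu(\eta')\nu(q).\tag{B.1}$$
*Then $\nu$ is a Dirac mass in the open quadrant, or it is carried by the boundary.*

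*Proof.* Put $w_\pm=\frac\varepsilon4\ln\Omega_\pm$. Then $\eta q'-\eta'q=2(\xi-\xi')\Psi$, where
$$\Psi(z,z')=G^{p+p'}e^{(s+s')\theta}=G\exp\big[(z+z')w_++(1/z+1/z')w_-\big],$$
and $\Psi=0$ on the boundary.

Let $\mathcal D$ be the set of complex $z\neq0$ with $|{\rm Re}\,R|+|{\rm Re}\,s|<1$. For $z,z'\in\mathcal D$ put $x_1={\rm Re}(R+R')/2$ and $x_2=|{\rm Re}(s+s')|/2$. Then $|x_1|+x_2<1$. As $Ge^{2|\theta|}\le E$,
$$|\Psi|\le E^{x_2}G^{1+x_1-x_2}\le(1+E+G^2)^{(1+x_1+x_2)/2}.\tag{B.2}$$
The last exponent is less than one. Hence $\mathcal H(z,z')=(z-z')\,\nu(\Psi(z,z'))$ is holomorphic on $\mathcal D\times\mathcal D$.

Since $\xi$ is a Möbius function of $z$, (B.1) shows that on $I\times I$ the function $\mathcal H$ is a constant multiple of the determinant of the vectors $[\varepsilon+(1+\gamma)z]\,(\nu(\eta),\nu(q))$ taken at $z$ and $z'$. Determinants of four plane vectors obey the Plücker relation. With $\mathcal H_{jl}=\mathcal H(z_j,z_l)$, it reads
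$$\mathcal H_{12}\mathcal H_{34}-\mathcal H_{13}\mathcal H_{24}+\mathcal H_{14}\mathcal H_{23}=0.\tag{B.3}$$
By analytic continuation in each variable, (B.3) holds on the component of $\mathcal D$ containing $I$. On the unit circle, $|R|\le\varepsilon$ and $s$ is imaginary. On the imaginary axis, both $R$ and $s$ are imaginary. The component therefore contains every non-zero imaginary number.

Fix a real $x$ and take $z_1=-z_3={\rm i}\tau$ and $z_2=-z_4={\rm i}(\tau+x)$. For these values $|\Psi|=G$, so $\mathcal H_{12}\mathcal H_{34}$ stays bounded as $\tau\to\infty$. Divide (B.3) by $4\tau^2$ and use dominated convergence:
$$\nu(G)^2=\big|\nu(Ge^{{\rm i}xw_+})\big|^2\qquad\text{for all real }x.$$
Replacing each $z_j$ by $1/z_j$ exchanges $w_+$ and $w_-$ and multiplies the three terms of (B.3) by a common factor. So the same identity holds for $w_-$.

If $\nu(G)=0$, then $\nu$ is carried by the boundary. Otherwise $w_+$ and $w_-$ have characteristic functions of modulus one under the probability measure $G\nu/\nu(G)$, and so both are constant. The restriction of $\nu$ to the open quadrant is then a single atom, of weight $\omega>0$. Since the entropy pairs vanish on the boundary, (B.1) with $z\ne z'$ gives $\omega=\omega^2$. ∎

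**Proposition B.** *On a bounded rectangle let $U_k\ge0$ be individually bounded, and let $\kappa\le X_k\le1$. Suppose $E_k+G_k^2+|\partial_rX_k|$ is bounded in $L^1$. Suppose that for each $z\in I$ there are fields $V_k$ such that:*

* *their first components are non-negative;*
* *their divergences are locally bounded as measures, uniformly in $k$;*
* *$V_k-(\eta(U_k),X_kq(U_k))$ is uniformly bounded and tends to zero in measure.*

*Then a subsequence of $U_k$ generates a Young measure which, at almost every point, is a Dirac mass in the open quadrant or is carried by the boundary.*

*Proof.* Let $\langle\cdot\rangle$ be the joint Young measure of a subsequence of $(U_k,X_k)$. Then $\langle E+G^2\rangle$ is finite almost everywhere. By (B.2) and $\eta\le KE^p$, the entropy pairs and their determinants are equi-integrable. Their weak limits are therefore given by $\langle\cdot\rangle$, and replacing the pairs by $V_k$ does not change these limits.

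Apply Lemma B1 to two of the fields $V_k$, and then to $V_k$ and $(0,X_k)$. Almost everywhere,
$$\langle X(\eta q'-\eta'q)\rangle=\langle\eta\rangle\langle Xq'\rangle-\langle\eta'\rangle\langle Xq\rangle,\qquad\langle X\eta\rangle=\langle X\rangle\langle\eta\rangle .$$
This holds first for rational $z,z'\in I$, and then for all by continuity. So the measure $\nu(g)=\langle Xg(U)\rangle/\langle X\rangle$ satisfies (B.1). It has the same null sets as the Young measure of $U_k$, and Lemma B2 completes the proof. ∎
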